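\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\SO}{\operatorname{SO}}

\begin{document}

\title[A Hurwitz inequality in all dimensions]
{Isometry groups of prime power order, and a Hurwitz inequality in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The order of a finite $p$-group of isometries of a closed $n$-manifold is bounded \emph{linearly} by the total mod $p$ Betti number, up to a power of the exponent of the group and a power of the logarithm of its order. The bound does not depend on the metric. It follows from a general lower bound for homology with coefficients in a unipotent local system. We deduce that every finite complex either has $p$-adic analytic pro-$p$ fundamental group or has almost linear homology growth along its Zassenhaus tower. We also show that the homology of finite covers detects whether the infrasolv tower of an aspherical manifold with large symmetry ends in a point.
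\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $n\geq1$, and let
$$G\ \leq\ \Isom(M)$$
be a finite group. For a prime $p$, which is fixed throughout, put
$$\beta(M)\ =\ \sum_i\dim H_i(M;\FF_p)\,.$$
We ask how large $G$ can be in comparison with $\beta(M)$.

When $M$ is aspherical, the \emph{continuous} symmetry of $M$ and of its universal cover is well understood. Farb and Weinberger \cite{FW} showed that it produces an orbibundle with locally homogeneous fibers, and Baues and Kamishima \cite{BK} organized it into a tower of infrasolv bundles. These results give no estimate for the \emph{finite} symmetry. The model for such an estimate is the theorem of Hurwitz: a finite group of orientation preserving isometries of a surface of genus $g\geq2$ has order at most $84(g-1)$. This bound is linear in the homology, and it holds for every metric.

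In higher dimensions there are linear bounds in terms of \emph{volume}, under strong geometric assumptions. This is the case for locally symmetric spaces, by the Kazhdan--Margulis theorem, and for varieties of general type \cite{HMX}. Van Limbeek \cite{vL} obtained bounds in terms of Ricci curvature, diameter and injectivity radius. Without geometric assumptions much less is known. Mann and Su \cite{MS} bounded the rank of an elementary abelian $p$-group acting on $M$ by a quantity which grows like a power of $\beta(M)$. For the order, this is exponential in a power of $\beta(M)$. The structure theorems of \cite{CMPS,CPS,Mu} concern a fixed manifold, and hold up to a subgroup whose index depends on that manifold.

In this paper we prove an inequality of Hurwitz type for all finite $p$-groups and in all dimensions. It applies in particular to the Sylow subgroups of any finite group of isometries.

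\subsection{The Hurwitz inequality}
The flat torus $T^n$ has $\beta=2^n$ and carries the groups $(\ZZ/q)^n$ for all $q$. So any such inequality has to involve the \emph{exponent} of $G$. For a $p$-group this is the largest order of an element. Our main result says that, up to logarithms, no other correction is needed.

\begin{introthm}[cf.\ Theorem \ref{thm:hurwitz}]\label{A}
Let $G$ be a group of isometries of $M$ of order $p^a>1$ and exponent $e$. Put $m=n(n+1)/2$. Then:
\begin{enumerate}
\item In all cases, $\ |G|\leq 2^n(m+3)\,(a^2e)^m\,\beta(M)$.
\item If $G$ acts freely, $\ |G|\leq (n+3)\,(a^2e)^n\,\beta(M)$.
\item If $G$ is abelian of rank $k$, $\ |G|\leq (n+3)\,(ke)^n\,\beta(M)$.
\end{enumerate}
\end{introthm}

\begin{remark}
Every smooth effective action of a finite group is isometric for some metric, so this is a statement about smooth actions. The power of $\beta(M)$ is optimal, and so is the power of $e$ in (2) and (3). Both facts are already visible on aspherical manifolds with large symmetry (Section \ref{sec:examples}).
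\end{remark}

For smooth actions, the Mann--Su bound becomes logarithmic, with the optimal leading term.

\begin{introcor}[cf.\ Corollary \ref{cor:rank}]\label{c1}
If $(\ZZ/p)^k$, $k\geq1$, acts effectively by isometries on $M$, then
$$k\ \leq\ \log_p\beta(M)+n+\log_p\big((n+3)k^n\big)\,.$$
\end{introcor}

A $p$-subgroup of $\mathrm{GL}(b,\ZZ)$ can have order exponential in $b$. Manifolds of a given dimension allow far less.

\begin{introcor}[cf.\ Corollary \ref{cor:faithful}]\label{c2}
If a finite $p$-group $G$ of isometries acts faithfully on $H_*(M;\QQ)$, then $|G|\leq C_n\,\beta(M)^{m+2}$, where $C_n$ depends only on $n$.
\end{introcor}

\begin{remark}
For elementary abelian $2$-groups a sharper result is available. VandeBogert \cite{VB} has proved Carlsson's conjecture that a free action of $(\ZZ/2)^k$ on a finite complex forces $\beta\geq2^k$, together with a version for non-free actions. For odd $p$, the algebraic form of Carlsson's conjecture is false \cite{IW}. Our inequality depends on the dimension. For $(\ZZ/p)^k$ it gives nothing when $k\leq n$, while for fixed $n$ and large $k$ it gives $\beta(M)\geq p^{k-o(k)}$. We know of no earlier linear, or even polynomial, bound for general $p$-groups.
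\end{remark}

\subsection{Homology with unipotent coefficients}
A local system is \emph{unipotent of length at most $\ell$} if it has a filtration with $\ell$ successive quotients, all of which are trivial local systems. Theorem \ref{A} rests on the following inequality, which holds over any field.

\begin{introthm}[cf.\ Theorem \ref{thm:unipotent}]\label{B}
Let $Y$ be a connected finite complex of dimension at most $d$, and let $V$ be a unipotent local system on $Y$ of length at most $\ell$. Then
$$\dim H_*(Y;V)\ \geq\ \frac{\dim V}{(d+3)\,\ell^{\,d}}\ .$$
\end{introthm}

The proof compares two estimates for the homology of a tensor power of a suitable quotient of $V$.

\begin{remark}
The proof has three sources. Iterated connecting maps for tensor powers of a short exact sequence are used in Berstein's work on Lusternik--Schnirelmann category \cite{Be}. Large layers of the radical filtration are the basis of Golod--Shafarevich type arguments. The idea of testing a short complex against a module with few syzygies and a large socle was suggested by the work of Eisenbud and Schreyer \cite{ES}. For two-term complexes over abelian group algebras, compare Adem and Swan \cite{AS}.
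\end{remark}

\subsection{Towers of coverings}
Applied to deck transformations, the Hurwitz inequality becomes a \emph{lower} bound for homology growth. Let $Y$ be a connected finite complex of dimension $d$ with fundamental group $\Gamma$. Let $D_j(\Gamma)$ be the mod $p$ dimension subgroups of $\Gamma$, let $Y_j\to Y$ be the covering associated to $D_{j+1}(\Gamma)$, and let $N_j$ be its degree. We call $(Y_j)$ the \emph{Zassenhaus tower} of $Y$.

\begin{introthm}[cf.\ Theorem \ref{thm:tower}]\label{C}
Either the pro-$p$ completion of $\Gamma$ is a $p$-adic analytic group, or for all $j\geq1$
$$\frac{N_j}{(d+3)\,(p\log_p^2N_j)^d}\ \leq\ \beta(Y_j)\ \leq\ c\,N_j\,,$$
where $c$ is the number of cells of $Y$.
\end{introthm}

\begin{remark}
Homology growth in analytic towers is studied by means of Iwasawa algebras \cite{CE,BLLS}. In the non-analytic case, the closest earlier result is due to Lackenby \cite{La}. He constructed subnormal series with almost linear growth of the first mod $p$ Betti number, with a smaller logarithmic loss, for a class of groups which includes those of hyperbolic $3$-manifolds. Theorem \ref{C} holds in every dimension and for every finite complex.
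\end{remark}

\subsection{Aspherical manifolds with large symmetry}
Following \cite{BK}, a closed aspherical Riemannian manifold has \emph{large symmetry} if its canonical infrasolv tower ends either in a point or in a locally homogeneous orbifold modelled on a semisimple group. The two cases are separated by a gap in homology growth.

\begin{introthm}[cf.\ Theorem \ref{thm:aspherical}]\label{D}
Let $M$ be a closed aspherical manifold. Suppose that $M$ has a metric of large symmetry, or that $\pi_1(M)$ is linear in characteristic zero. Then exactly one of the following holds:
\begin{enumerate}
\item $\pi_1(M)$ is virtually polycyclic, and $\beta$ is bounded on the connected finite covers of $M$.
\item For some $\delta>0$, there are connected covers $M'$ of arbitrarily large degree $N$ with $\beta(M')\geq N^\delta$.
\end{enumerate}
For a metric of large symmetry, $(1)$ holds if and only if the infrasolv tower ends in a point.
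\end{introthm}

Farb and Weinberger conjecture a metric-independent bound for the index of $\pi_1(M)$ in the isometry group of the universal cover \cite[Conjecture 1.6]{FW}. Here $M$ is aspherical, smoothly irreducible and not locally symmetric, and $\pi_1(M)$ has no non-trivial normal abelian subgroup. We do not prove this conjecture. Our bounds concern isometries of $M$ itself, and they involve the orders of individual elements. We also leave open the following

\smallskip\noindent
\emph{Question: Can the exponent $m$ in Theorem \ref{A}\,$(1)$ be replaced by $n$?}

\medskip
\paragraph{\em Organization of the paper}
Section \ref{sec:prel} collects facts on local systems, group algebras and isometric actions. Theorem \ref{B} is proved in Section \ref{sec:unipotent}, and Theorem \ref{A} and its corollaries in Section \ref{sec:isom}. Section \ref{sec:towers} treats towers of coverings. Section \ref{sec:examples} gives examples, and Section \ref{sec:aspherical} contains the application to aspherical manifolds.

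\section{Preliminaries}\label{sec:prel}

\subsection{Local systems}\label{sec:local}
Let $Y$ be a connected finite complex or a closed connected manifold, and let $\Bbbk$ be a field. A \emph{local system} is a finite-dimensional $\Bbbk[\pi_1(Y)]$-module $V$. We write
$$|V|=\dim V,\qquad h_j(V)=\dim H_j(Y;V),$$
$$h(V)=\sum_jh_j(V),\qquad \chi(V)=\sum_j(-1)^jh_j(V)\,.$$
Tensor products are taken over $\Bbbk$ and carry the diagonal action. A local system is unipotent if and only if all its composition factors are trivial. Therefore submodules, quotients and tensor products of unipotent systems are unipotent.

Let $t$ be the largest integer with $H_t(Y;\Bbbk)\neq0$. Thus $0\leq t\leq\dim Y$.

\begin{lemma}\label{lem:devissage}
Let $W$ be a unipotent local system.
\begin{enumerate}
\item $h_j(V\otimes W)\leq|W|\,h_j(V)$ for every local system $V$ and all $j$.
\item $h_j(W)=0$ for $j>t$, and $\chi(W)=|W|\,\chi(Y)$.
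\item If $W'\subseteq W$ is a submodule, then $h_t(W')\leq h_t(W)$. If $W'$ is trivial, then $|W'|\leq h_t(W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A composition series of $W$ gives a filtration of $V\otimes W$ with $|W|$ quotients, each isomorphic to $V$. The long exact homology sequences give (1). Taking $V=\Bbbk$, and using that $\chi$ is additive, we get (2). By (2), $H_{t+1}(Y;W/W')=0$. Hence $H_t(Y;W')\to H_t(Y;W)$ is injective. If $W'$ is trivial, then $H_t(Y;W')=H_t(Y;\Bbbk)\otimes W'$ has dimension at least $|W'|$.
\end{proof}

\subsection{Group algebras of $p$-groups}
For a group $G$, let $J$ be the augmentation ideal of $\FF_pG$, and let $D_j(G)=G\cap(1+J^j)$ be the dimension subgroups. If $G$ is a finite $p$-group, its \emph{Loewy length} $\ell(G)$ is the least $\ell$ with $J^\ell=0$. Clearly $\ell(G')\leq\ell(G)$ for every subgroup $G'$. We use the formulas of Jennings and Lazard (see \cite{Je} and \cite[Chapters 11, 12]{DDMS}):
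\begin{equation}\label{eq:jennings}
\ell(G)=1+(p-1)\sum_{j\geq1}j\,d_j\,,\qquad D_j(G)=\prod_{ip^s\geq j}\gamma_i(G)^{p^s}.
\end{equation}
Here $p^{d_j}=[D_j(G):D_{j+1}(G)]$, and $\gamma_i(G)$ is the lower central series.

\begin{lemma}\label{lem:loewy}
Let $G$ have order $p^a>1$ and exponent $e$.
\begin{enumerate}
\item $\ell(G)\leq a^2e$.
\item If $G$ is abelian of rank $k$, then $e\leq\ell(G)\leq ke$.
\item If $D_{j+1}(G)=1$ and $d_1,\dots,d_j$ are all non-zero, then $\ell(G)\leq pa^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\sum d_j=a$. The group $\gamma_i(G)^{p^s}$ is trivial unless $i\leq a$ and $p^s\leq e/p$. So $d_j=0$ for $j>ae/p$, and
$$\ell(G)\ \leq\ 1+(p-1)a^2e/p\ \leq\ a^2e\,.$$
If $G=\prod_{i=1}^k\ZZ/q_i$, then $\FF_pG=\FF_p[y_1,\dots,y_k]/(y_1^{q_1},\dots,y_k^{q_k})$. Hence $\ell(G)=1+\sum(q_i-1)$, which gives (2). In (3) we have $j\leq a$, so $\ell(G)\leq1+(p-1)a^2$.
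\end{proof}

\subsection{Fixed sets and frames}
Let $M$ be a closed connected Riemannian $n$-manifold. An isometry of $M$ is determined by its value and its derivative at one point. If $H$ is a finite $p$-group of isometries, then $M^H$ is a finite union of closed submanifolds, and Smith theory \cite[Chapter III]{Br} gives
\begin{equation}\label{eq:smith}
\beta(M^H)\ \leq\ \beta(M)\,.
\end{equation}

\begin{lemma}\label{lem:frames}
The orthonormal frame bundle $P$ of $M$ is a closed manifold of dimension $n(n+1)/2$, on which $\Isom(M)$ acts freely. Moreover, $\beta(P)\leq2^n\beta(M)$.
\end{lemma}

\begin{proof}
Only the inequality needs proof. Let $\hat M=P/\SO(n)$ be the orientation double cover. Its homology is that of $M$ with coefficients in $\FF_p[\ZZ/2]$. For $p=2$ this system is unipotent. For odd $p$ it is the sum of the trivial system and the orientation system, and these have the same total homology by Poincar\'e duality. In both cases $\beta(\hat M)\leq2\beta(M)$.

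The group $\SO(n)$ is connected and has a cell decomposition with $2^{n-1}$ cells. So the Serre spectral sequence of $P\to\hat M$ gives $\beta(P)\leq2^{n-1}\beta(\hat M)$.
\end{proof}

\section{Homology with unipotent coefficients}\label{sec:unipotent}

We keep the notation of Section \ref{sec:local}. Fix a unipotent local system $V\neq0$, and put $v=|V|$.

\subsection{Tensor powers of a quotient}
A quotient of $V$ may have much more homology than $V$. The next lemma shows that, in low degrees, its tensor powers are nevertheless controlled by $h(V)$.

\begin{lemma}\label{lem:powers}
Let $K\subseteq V$ be a submodule and $Q=V/K$. For every unipotent local system $W$ and all integers $0\leq j<s$,
$$h_j(Q^{\otimes s}\otimes W)\ \leq\ v^{s-1}\,|W|\,\sum_{i=0}^jh_i(V)\,.$$
\end{lemma}

\begin{proof}
We use induction on $j$, for all $s>j$ and all $W$ simultaneously. Tensor the sequence $0\to K\to V\to Q\to0$ with $Q^{\otimes(s-1)}\otimes W$. The long exact sequence gives
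$$h_j(Q^{\otimes s}\otimes W)\ \leq\ h_j\big(V\otimes Q^{\otimes(s-1)}\otimes W\big)+h_{j-1}\big(Q^{\otimes(s-1)}\otimes K\otimes W\big)\,.$$
By Lemma \ref{lem:devissage}\,(1), the first term on the right is at most $v^{s-1}|W|\,h_j(V)$. The second term vanishes if $j=0$. If $j\geq1$, we apply the induction hypothesis to $j-1<s-1$ and the unipotent system $K\otimes W$. It bounds the second term by
$$v^{s-2}\,|K|\,|W|\sum_{i<j}h_i(V)\,.$$
Since $|K|\leq v$, the lemma follows.
\end{proof}

\subsection{The main inequality}

\begin{theorem}\label{thm:unipotent}
Suppose that $V$ has a trivial subquotient of dimension $\lambda\geq1$. Then
\begin{equation}\label{eq:main}
\lambda^t\ \leq\ (t+3)\,v^{t-1}\,h(V)\,.
\end{equation}
In particular, if $V$ has length at most $\ell$ and $\dim Y\leq d$, then
$$v\ \leq\ (d+3)\,\ell^{\,d}\,h(V)\,.$$
\end{theorem}

\begin{proof}
If $t=0$, then $h(V)=\chi(V)=v$ by Lemma \ref{lem:devissage}\,(2), and \eqref{eq:main} holds. So assume $t\geq1$.

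Choose $K\subseteq V$ such that $Q=V/K$ contains a trivial submodule $L$ of dimension $\lambda$. Put
$$U\ =\ Q^{\otimes(t-1)},\qquad\text{so that}\quad|U|\leq v^{t-1}.$$
The system $U\otimes Q$ contains the trivial submodule $L^{\otimes t}$. By Lemma \ref{lem:devissage}\,(3) and the exact sequence $0\to U\otimes K\to U\otimes V\to U\otimes Q\to0$,
\begin{equation}\label{eq:step1}
\lambda^t\ \leq\ h_t(U\otimes Q)\ \leq\ h_t(U\otimes V)+h_{t-1}(U\otimes K)\,.
\end{equation}

We estimate the last term by means of the Euler characteristic. Since $U\otimes K$ has no homology above degree $t$,
\begin{equation}\label{eq:step2}
h_{t-1}(U\otimes K)\ \leq\ h_t(U\otimes K)+|\chi(U\otimes K)|+\sum_{i=1}^{\lfloor t/2\rfloor}h_{t-2i}(U\otimes K)\,.
\end{equation}
It remains to bound three kinds of terms. By Lemma \ref{lem:devissage}\,(3) and (1),
$$h_t(U\otimes K)\ \leq\ h_t(U\otimes V)\ \leq\ v^{t-1}h(V)\,.$$
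By Lemma \ref{lem:devissage}\,(2),
$$|\chi(U\otimes K)|\ =\ |U|\,|K|\,|\chi(Y)|\ \leq\ v^{t-1}|\chi(V)|\ \leq\ v^{t-1}h(V)\,.$$
For $1\leq i\leq\lfloor t/2\rfloor$ we have $0\leq t-2i<t-1$. So Lemma \ref{lem:powers}, with $s=t-1$ and $W=K$, gives
$$h_{t-2i}(U\otimes K)\ \leq\ v^{t-2}\,|K|\,h(V)\ \leq\ v^{t-1}h(V)\,.$$
Inserting these bounds into \eqref{eq:step1} and \eqref{eq:step2}, we obtain
$$\lambda^t\ \leq\ \big(3+\lfloor t/2\rfloor\big)\,v^{t-1}h(V)\,.$$
This proves \eqref{eq:main}.

If $V$ has length at most $\ell$, one of the trivial quotients of its filtration has dimension $\lambda\geq v/\ell$. Then \eqref{eq:main} gives $v\leq(t+3)\ell^{\,t}h(V)$, and $t\leq d$.
\end{proof}

\subsection{Regular coverings}

\begin{corollary}\label{cor:covering}
Let $G$ be a finite $p$-group and $X\to Y$ a principal $G$-bundle. Suppose that $Y$ is non-empty, and is a finite complex or a finite disjoint union of closed manifolds, of dimension at most $d$. Then
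$$|G|\ \leq\ (d+3)\,\ell(G)^d\,\beta(X)\,.$$
\end{corollary}

\begin{proof}
Replacing $Y$ by one of its components, and $X$ by the preimage of that component, does not increase $\beta(X)$. So we may assume that $Y$ is connected. Then $H_*(X;\FF_p)=H_*(Y;V)$, where $V=\FF_pG$ and $\pi_1(Y)$ acts through the monodromy $\pi_1(Y)\to G$. The powers of the augmentation ideal show that $V$ is unipotent of length at most $\ell(G)$. Now apply Theorem \ref{thm:unipotent}.
\end{proof}

\section{Isometry groups of prime power order}\label{sec:isom}

Let $M$ be a closed connected Riemannian manifold of dimension $n\geq1$, and put $m=n(n+1)/2$.

\subsection{Proof of the Hurwitz inequality}
In view of Lemma \ref{lem:loewy}, the following statement implies Theorem \ref{A}.

\begin{theorem}\label{thm:hurwitz}
Let $G\leq\Isom(M)$ be a non-trivial finite $p$-group. Then
$$|G|\ \leq\ 2^n(m+3)\,\ell(G)^m\,\beta(M)\,.$$
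If $G$ acts freely, or if $G$ is abelian, then
$$|G|\ \leq\ (n+3)\,\ell(G)^n\,\beta(M)\,.$$
\end{theorem}

\begin{proof}
For the first inequality, apply Corollary \ref{cor:covering} to the free action of $G$ on the frame bundle and use Lemma \ref{lem:frames}. If $G$ acts freely on $M$, apply Corollary \ref{cor:covering} to $M\to M/G$.

Now let $G$ be abelian of exponent $e$, and let $\Omega$ be the subgroup of elements of order dividing $p$. Among the stabilizers $\Omega_x$, $x\in M$, choose one of maximal order, say $H\cong(\ZZ/p)^s$. Put
$$F\ =\ M^H\ \neq\ \emptyset\,.$$
At each point of $F$ the group $H$ acts faithfully on the normal space. A faithful real representation of $(\ZZ/p)^s$ has dimension at least $s$. So every component of $F$ has dimension at most $n-s$. By \eqref{eq:smith}, $\beta(F)\leq\beta(M)$.

Choose a subgroup $G'\leq G$ which is maximal subject to $G'\cap H=1$. By maximality, every subgroup of order $p$ in $G/G'$ lies in the image of $H$. Hence $G/G'$ has rank at most $s$, and
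$$[G:G']\ \leq\ e^s\ \leq\ \ell(G)^s.$$
Since $G$ is abelian, $G'$ preserves $F$. It acts freely there. Indeed, if an element of order $p$ in $G'$ fixed a point $y\in F$, then $\Omega_y$ would contain $H$ properly. Corollary \ref{cor:covering}, applied to $F\to F/G'$, gives
$$|G'|\ \leq\ (n+3)\,\ell(G)^{n-s}\,\beta(M)\,.$$
Multiplying the last two inequalities finishes the proof.
\end{proof}

\subsection{Consequences}

\begin{corollary}\label{cor:rank}
If $(\ZZ/p)^k\leq\Isom(M)$ and $k\geq1$, then
$$p^{k-n}\ \leq\ (n+3)\,k^n\,\beta(M)\,.$$
\end{corollary}

\begin{proof}
This is the abelian case of Theorem \ref{thm:hurwitz}, with $\ell(G)\leq kp$.
\end{proof}

\begin{corollary}\label{cor:faithful}
For every $0<\varepsilon<1$ there is a constant $C(n,\varepsilon)$, independent of $p$ and $M$, such that every finite $p$-group $G\leq\Isom(M)$ of exponent $e$ satisfies
\begin{equation}\label{eq:eps}
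|G|^{1-\varepsilon}\ \leq\ C(n,\varepsilon)\,e^m\,\beta(M)\,.
\end{equation}
If $G$ acts faithfully on $H_*(M;\QQ)$, then $|G|\leq C_n\,\beta(M)^{m+2}$.
\end{corollary}

\begin{proof}
Write $|G|=p^a$. Then $a^{2m}\leq(\log_2|G|)^{2m}$ is at most a constant multiple of $|G|^\varepsilon$. So \eqref{eq:eps} follows from Theorem \ref{A}\,(1).

A rational matrix of prime power order $e>1$ has a primitive $e$-th root of unity as an eigenvalue. Its size is therefore at least $\varphi(e)\geq e/2$. If $G$ acts faithfully on $H_*(M;\QQ)$, it follows that
$$e\ \leq\ 2\dim H_*(M;\QQ)\ \leq\ 2\beta(M)\,.$$
Now use \eqref{eq:eps} with $\varepsilon=1/(m+2)$.
\end{proof}

\section{Towers of coverings}\label{sec:towers}

Let $Y$ be a connected finite complex of dimension $d$ with $c$ cells, and let $\Gamma=\pi_1(Y)$. A covering of degree $N$ has $cN$ cells, so its total Betti number is at most $cN$.

\subsection{Arbitrary $p$-coverings}

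\begin{proposition}\label{prop:general}
Let $X_j\to Y$ be regular coverings whose deck groups are $p$-groups of orders $N_j\to\infty$ and exponents $e_j$. Then
$$\liminf_{j\to\infty}\frac{\log\beta(X_j)}{\log N_j}\ \geq\ 1-d\cdot\limsup_{j\to\infty}\frac{\log e_j}{\log N_j}\,.$$
In particular, $\beta(X_j)=N_j^{1-o(1)}$ whenever $e_j=N_j^{o(1)}$.
\end{proposition}

\begin{proof}
By Corollary \ref{cor:covering} and Lemma \ref{lem:loewy}\,(1),
$$N_j\ \leq\ (d+3)\,(e_j\log_p^2N_j)^d\,\beta(X_j)\,.$$
Take logarithms.
\end{proof}

\subsection{The Zassenhaus tower}
Let $\hat\Gamma$ be the pro-$p$ completion of $\Gamma$. The group
$$G_j\ =\ \Gamma/D_{j+1}(\Gamma)\ =\ \hat\Gamma/D_{j+1}(\hat\Gamma)$$
is a finite $p$-group, and it is the deck group of $Y_j\to Y$. We use Lazard's criterion \cite[Theorem 11.4 and Chapter 8]{DDMS}: \emph{a finitely generated pro-$p$ group is $p$-adic analytic if and only if $D_i=D_{i+1}$ for some $i$.}

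\begin{theorem}\label{thm:tower}
Suppose that $\hat\Gamma$ is not $p$-adic analytic, and put $N_j=|G_j|$. Then for all $j\geq1$
$$\beta(Y_j)\ \geq\ \frac{N_j}{(d+3)\,(p\log_p^2N_j)^d}\ .$$
\end{theorem}

\begin{proof}
By the second formula in \eqref{eq:jennings}, the dimension subgroups of $G_j$ are the images of those of $\hat\Gamma$. So $D_{j+1}(G_j)=1$. By Lazard's criterion, $D_i(G_j)\neq D_{i+1}(G_j)$ for $1\leq i\leq j$. Lemma \ref{lem:loewy}\,(3) gives $\ell(G_j)\leq p\log_p^2N_j$. Now apply Corollary \ref{cor:covering}.
\end{proof}

\section{Examples}\label{sec:examples}

The manifolds in this section are aspherical and locally homogeneous, and they have large symmetry.

\begin{example}[Dependence on the exponent]
Let $q$ be a power of $p$. The group $G=(\ZZ/q)^n$ acts freely by translations on the flat torus $T^n$. Here
$$|G|=q^n,\qquad\beta(T^n)=2^n,\qquad\ell(G)=n(q-1)+1\,.$$
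So the power $e^n$ in Theorem \ref{A}\,(2) and (3) cannot be lowered. Neither can the power $\ell^{\,d}$ in Theorem \ref{B}.
\end{example}

\begin{example}[Dependence on the homology]
Let $G$ be any group of order $p^a>1$, and let $n\geq2$. The group $G$ is generated by $k=\max(2,a)$ elements, so it is a quotient of the fundamental group of a hyperbolic surface of genus $k$. The associated covering surface $\Sigma$ satisfies
$$\beta(\Sigma)\ =\ 4+2(k-1)|G|\ \leq\ 2k|G|\,.$$
Thus $G$ acts freely and isometrically on $M=\Sigma\times T^{n-2}$, and
$$\beta(M)\ \leq\ 2^na\,|G|\,.$$

Compare this with Theorem \ref{A}. Fix $n\geq2$ and a bound on the exponent of $G$. Then \emph{the least total Betti number of a closed connected $n$-manifold with a smooth effective action of $G$ is $|G|^{1+o(1)}$} as $|G|\to\infty$. Taking $G$ elementary abelian shows that the term $\log_p\beta(M)$ in Corollary \ref{c1} is optimal.
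\end{example}

\begin{example}[Growth need not be linear]
Let $Y=\Sigma\times S^1$, where $\Sigma$ has genus $g\geq2$. The pro-$p$ completion of $\pi_1(Y)$ maps onto a non-abelian free pro-$p$ group, so it is not analytic. The Zassenhaus tower of $Y$ is the product of the towers of the two factors. If these have degrees $N_j'$ and $q_j$, then
$$\beta(Y_j)=8+4(g-1)N_j'\,,\qquad N_j=N_j'\,q_j\,,\qquad q_j\to\infty\,.$$
Hence $\beta(Y_j)/N_j\to0$, and some loss in Theorem \ref{C} is unavoidable.
\end{example}

\section{Application to aspherical manifolds}\label{sec:aspherical}

\subsection{Linear quotients}
We need two known results.

The first is a consequence of strong approximation, the \emph{Lubotzky alternative} \cite[Window 9]{LS}. Let $\Lambda$ be a finitely generated linear group in characteristic zero which is not virtually solvable. Then there are a subgroup $\Lambda_1$ of finite index and a non-trivial connected semisimple $\QQ$-group $\mathbf S$ with the following property. For every finite set $T$ of sufficiently large primes, $\Lambda_1$ maps onto $\prod_{q\in T}\mathbf S(\FF_q)$.

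The second is \emph{Linnik's theorem} \cite{Li}. There are absolute constants $c_0$ and $L$ such that every invertible residue class modulo $u$ contains a prime $q\leq c_0u^L$.

\begin{proposition}\label{prop:linear}
Let $M$ be a closed connected $n$-manifold. Suppose that a finite index subgroup of $\pi_1(M)$ has a quotient which is linear in characteristic zero and not virtually solvable. Then, for some $\delta>0$, there are connected covers $M'$ of arbitrarily large degree $N$ with $\beta(M')\geq N^\delta$.
\end{proposition}

\begin{proof}
There is a connected finite cover $M_1$ of $M$ whose fundamental group maps onto a group $\Lambda_1$ as above. Fix a prime $r>n+1$ different from $p$, and let $u$ be a large power of $p$. By Linnik's theorem there are primes $q_1,\dots,q_{n+1}$ with
$$q_i\equiv1\pmod u,\qquad q_i\equiv i\pmod r,\qquad q_i\leq c_0(ru)^L.$$
They are distinct and larger than $u$. Let $M'\to M_1$ be the connected regular covering with group $\prod_i\mathbf S(\FF_{q_i})$. Its degree $N$ over $M$ satisfies $N\leq c_1u^{L_1}$, where $c_1$ and $L_1$ do not depend on $u$.

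A non-trivial connected semisimple group over a finite field is quasi-split, and so it contains a one-dimensional split torus. Hence $\mathbf S(\FF_{q_i})$ contains a cyclic group of order $q_i-1$. It follows that $(\ZZ/u)^{n+1}$ acts freely on $M'$. In particular, $N\geq u^{n+1}$. By Corollary \ref{cor:covering} and Lemma \ref{lem:loewy}\,(2),
$$\beta(M')\ \geq\ \frac{u}{(n+3)(n+1)^n}\ .$$
For large $u$, the claim follows with any positive $\delta<1/L_1$.
\end{proof}

\subsection{The end of the infrasolv tower}

\begin{theorem}\label{thm:aspherical}
Let $M$ be a closed aspherical $n$-manifold and $\Gamma=\pi_1(M)$.
\begin{enumerate}
\item If $\Gamma$ is virtually polycyclic, then $\beta$ is bounded on the connected finite covers of $M$.
\item If $\Gamma$ is linear in characteristic zero and not virtually polycyclic, then the conclusion of Proposition \ref{prop:linear} holds.
\item Suppose that $M$ has a metric of large symmetry. If its infrasolv tower ends in a point, then $\Gamma$ is virtually polycyclic. Otherwise the conclusion of Proposition \ref{prop:linear} holds.
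\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $\Gamma_0$ be a normal poly-$\ZZ$ subgroup of finite index $f$ in $\Gamma$. Its Hirsch length is $n$. Let $\Gamma'\leq\Gamma$ have finite index. Then $\Gamma'\cap\Gamma_0$ is poly-$\ZZ$ of Hirsch length $n$. By the Wang sequence, its total mod $p$ Betti number is at most $2^n$. The quotient $E=\Gamma'/(\Gamma'\cap\Gamma_0)$ has order at most $f$. The bar resolution gives $\dim H_s(E;W)\leq f^s\dim W$ for every $\FF_pE$-module $W$. Since $\Gamma'$ has no homology above degree $n$, the Hochschild--Serre spectral sequence bounds its total Betti number by $2^n\sum_{s=0}^nf^s$.

(2) A virtually solvable Poincar\'e duality group is virtually polycyclic \cite{Bi}. So $\Gamma$ is not virtually solvable, and Proposition \ref{prop:linear} applies.

(3) Let $Z/\Theta$ be the base of the tower, where $Z$ is contractible and $\Theta\leq\Isom(Z)$ is the image of $\Gamma$. By \cite[Sections 4 and 5]{BK}, the group $\Theta$ is discrete and cocompact, and each step of the tower has virtually polycyclic kernel. If $Z$ is a point, then $\Gamma$ is virtually polycyclic.

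Otherwise $S=\Isom(Z)^0$ is a non-trivial semisimple group of non-compact type which acts transitively on $Z$. Since point stabilizers in $\Isom(Z)$ are compact, $S$ has finite index in $\Isom(Z)$. Hence $\Theta\cap S$ has finite index in $\Theta$, and it is a uniform lattice in $S$. Its image under the adjoint representation is linear, and by the Borel density theorem it is not virtually solvable. So Proposition \ref{prop:linear} applies.
\end{proof}

The two growth behaviours exclude each other, so Theorem \ref{D} follows.

\end{document}
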